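\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{algorithm}
\usepackage[noend]{algorithmic}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\rk}{rank}
\newcommand{\eps}{\varepsilon}
\newcommand{\Count}{\textnormal{\textsc{Count}}}

\title{Bichromatic Sorting with Optimal Competitive Ratio,\\ and a Polynomial Lower Bound for General Prices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In sorting with priced information [Charikar, Fagin, Guruswami, Kleinberg, Raghavan, Sahai, STOC 2000], every comparison has its own price, and an algorithm is measured against the cheapest proof of the sorted order. In the bichromatic case the $N$ keys have two colors, and comparisons within a color are the expensive ones. Goswami and Jacob gave a randomized algorithm for this case with competitive ratio $O(\log^3 N)$. They left open both the optimal ratio and the existence of a deterministic algorithm with a similar guarantee.

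We give a deterministic polynomial-time algorithm with the optimal ratio $O(\log N)$. It works for any number of colors and does not need to know the prices. We also give a randomized algorithm whose expected cost, for two colors, is optimal up to a constant factor for every pattern of colors in the sorted order.

No such theorem holds for general prices. With four distinct prices, we show that every randomized algorithm can be forced to have ratio $\Omega(N^{1/9})$.
\end{abstract}

\section{Introduction and main results}

Charikar, Fagin, Guruswami, Kleinberg, Raghavan and Sahai~\cite{CFGKRS} asked how to evaluate a function when every query has a price, and proposed to compare a strategy with the cheapest proof of its answer. An instance of \emph{sorting with priced information} consists of $N\ge2$ distinct keys and a known price in $[0,\infty]$ for comparing each pair. The cheapest proof compares every key with its successor in the sorted order. We call this path the \emph{Hamiltonian}, write $H$ for its cost, and assume that $H$ is finite. An algorithm has \emph{competitive ratio} $\rho$ if its cost, or its expected cost if it is randomized, is at most $\rho H$ on every instance. For equal prices the best ratio is $\Theta(\log N)$.

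As a first test of unequal prices, \cite{CFGKRS} suggested what is now called \emph{bichromatic sorting}. The keys are red or blue. A red--blue comparison costs $1$, a red--red comparison costs $\alpha\ge1$, and a blue--blue comparison costs $\beta\ge1$. Goswami and Jacob~\cite{GJ} showed that their randomized algorithm InversionSort costs $O(H\log^3N)$ with high probability. They also introduced \emph{multichromatic sorting}. Here there are any number of colors, two keys of different colors are compared at price $1$, and two keys of color $c$ are compared at a price $\gamma_c\in[1,\infty]$.

This paper answers the following questions, of which the first two are raised in~\cite{GJ}: \textit{Can bichromatic sorting be done with ratio $O(\log N)$? Can it be done deterministically? Does a polylogarithmic ratio extend to arbitrary prices?}

\subsection{Related Work}

To our knowledge, $O(\log^3N)$ was the best ratio known for bichromatic sorting. Gupta and Kumar obtained polylogarithmic ratios for monotone prices~\cite{GK01} and for metric prices~\cite{GK05}. Neither class contains the bichromatic prices with large $\alpha$ and $\beta$.

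The case of prices in $\{1,\infty\}$ is called generalized sorting. Huang, Kannan and Khanna~\cite{HKK} solved it with $\widetilde O(N^{3/2})$ comparisons, and improvements followed in~\cite{KN,BF}. Very recently Daliri and Mackey~\cite{DM}, refining an $O(N\log^4N)$ algorithm of Khanna, Putterman and Song, reached $O(N\log N)$ expected comparisons. These results require every edge of the Hamiltonian to have price $1$, so they apply to bichromatic sorting only when the colors alternate.

For general prices the known ratio is $O(N)$~\cite{GK01}. Jiang, Wang, Zhang and Zhang~\cite{JWZZ} obtained $\widetilde O(N^{1-1/(2w)})$ for $w$ distinct prices, and Goswami and Jacob~\cite{GJ2} obtained $\widetilde O(N^{3/4})$ for the prices $\{0,1,N,\infty\}$. Both papers point out that the $\Omega(N)$ lower bound for finding the maximum does not transfer to sorting. We know of no earlier lower bound for sorting beyond $\Omega(\log N)$.

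\noindent\textit{Nuts and bolts:} When the colors alternate and monochromatic comparisons are forbidden, we have a version of the nuts-and-bolts problem. Alon, Blum, Fiat, Kannan, Naor and Ostrovsky~\cite{ABFKNO} used expanders to match nuts and bolts deterministically with $N\log^{O(1)}N$ comparisons. Bradford~\cite{Bradford} and Koml\'os, Ma and Szemer\'edi~\cite{KMS} reached $O(N\log N)$, the latter by adapting the AKS network~\cite{AKS}. Any deterministic algorithm with ratio $O(\log N)$ has to recover this bound as a special case.

\subsection{Our Results}

Following~\cite{GJ}, a \emph{stripe} is a maximal run of keys of one color in the sorted order. Let $h_c$ be the number of edges of the Hamiltonian that join two keys of color $c$. Then $H\ge N-1$ and $H\ge\sum_c\gamma_ch_c$. Throughout, $\infty\cdot0=0$, logarithms are binary, and implied constants are absolute.

\begin{theorem}[Optimal Competitiveness of SweepSort]\label{thm:main}
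There is a deterministic polynomial-time algorithm SweepSort for multichromatic sorting that makes $O(N\log N)$ comparisons, of which $O(h_c\log N)$ are between two keys of color $c$, for every color $c$. In particular, its cost on every instance is $O(H\log N)$.
\end{theorem}

This ratio is optimal for all $\alpha,\beta\ge1$, even among randomized algorithms: alternating instances have $H=N-1$ and need $\Omega(N\log N)$ comparisons. Together with the simple cases from~\cite{GJ} recalled in Appendix~\ref{app:other}, the theorem gives a deterministic $O(\log N)$ ratio for all $\alpha,\beta\ge0$.

The constant in Theorem~\ref{thm:main} is very large. Randomization gives a much smaller constant and a finer bound. For a stripe $S$, let $\gamma_S$ be the price of a comparison inside $S$.

\begin{theorem}[Optimality for Every Color Pattern]\label{thm:pattern}
There is a randomized algorithm StripeSort for multichromatic sorting that never errs and has expected cost
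\[
O\Bigl(N\log N+\sum_{\text{stripes }S}\gamma_S\,|S|\log|S|\Bigr).
\]
For two colors and $N\ge3$, fix any sequence of colors and choose a sorted order with that sequence uniformly at random. Then the expected cost of every algorithm that never errs is at least a constant times this expression, even if the algorithm knows the sequence.
\end{theorem}

This is instance optimality in the spirit of Afshani, Barbay and Chan~\cite{ABC}. After Theorem~\ref{thm:main} and~\cite{DM}, one might expect ratio $O(\log N)$ for all prices. This is false.

\begin{theorem}[Lower Bound for General Prices]\label{thm:lower}
For every sufficiently large $N$ there are prices in $\{0,1,s,\infty\}$, with $s=\Theta(N^{2/9})$, for which every randomized sorting algorithm has competitive ratio $\Omega(N^{1/9})$.
\end{theorem}

\noindent\textbf{Future Directions:} We do not know whether the finer bound of Theorem~\ref{thm:pattern} can be attained deterministically. For general prices, the exponent of the best ratio is now between $1/9$ and $1$, and we have no reason to think that $1/9$ is tight.

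\noindent\textbf{Roadmap:} Section~\ref{sec:def} defines SweepSort, Section~\ref{sec:structure} reduces its analysis to two lemmas, and Section~\ref{sec:analysis} proves them. Sections~\ref{sec:stripe} and~\ref{sec:lower} prove Theorems~\ref{thm:pattern} and~\ref{thm:lower}, and can be read independently of the rest.

\section{SweepSort: Definition}\label{sec:def}

SweepSort keeps all keys in one array and improves the array in phases. A phase first carries badly misplaced keys to roughly the right place, and then estimates the rank of each key from the keys around it. Approximate ranking along an expander goes back to~\cite{AKS,ABFKNO}, and passes in both directions at shrinking scales appear in Goodrich's Zig-zag Sort~\cite{Goodrich}. Our passes test keys against reference blocks that stay fixed during the phase.

Let $\eps=2^{-12}$ and $M_0=4^{11}$, and let $n$ be the least power of $4$ with $n\ge\max\{20N,M_0\}$. We append $n-N$ artificial keys to the array, in increasing order. They exceed all real keys and each has a color of its own. Comparisons that involve them need no query. We write $\rk(u)\in\{1,\dots,n\}$ for the position of $u$ in the sorted order.

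\begin{definition}[Disorder]
An array has \emph{disorder} at most $D$ if, for every $t$, at most $D$ of its first $t$ entries have rank greater than $t$. Equivalently, at most $D$ of the other entries have rank at most $t$.
\end{definition}

The phases have \emph{scales} $M=n,n/4,\dots,M_0$. The phase of scale $M$ will start with disorder at most $M/20$, and it uses the parameters
\[
\theta=\eps M,\qquad \zeta=\eps^2M,\qquad m=16M .
\]
Note that $\theta$ is an even integer and $m$ is a square.

\subsection{Counting by sampling}\label{sec:count}

For every square $m$ there is an explicit $8$-regular multigraph on $m$ vertices whose nontrivial eigenvalues have absolute value at most $5\sqrt2$ (\cite{GG}; see \cite[Section~8]{HLW}). A fixed power of it is a $d$-regular multigraph $\Gamma$, with $d$ an absolute constant, whose nontrivial eigenvalues have absolute value at most $\lambda d$, where $\lambda=2^{-41}$.

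The procedure $\Count(X,Y,\Lambda)$ takes two sets $X,Y$ of at most $m$ keys each and a set $\Lambda$ of \emph{licensed} colors. For $x\in X$, let $Y(x)=Y$ if the color of $x$ is licensed. Otherwise let $Y(x)$ consist of the keys of $Y$ whose color differs from that of $x$. The procedure estimates
\[
a(x)=|\{y\in Y(x): y<x\}| .
\]
It places the keys of $X$ on distinct vertices of $\Gamma$, and separately does the same with $Y$. For each edge from the vertex of $x$ to the vertex of some $y\in Y(x)\setminus\{x\}$, it compares $x$ with $y$. The estimate $\hat a(x)$ is $m/d$ times the number of these edges with $y<x$. A call makes $O(M)$ comparisons, and it compares two keys of the same color only if that color is licensed.

\subsection{Sweeps}\label{sec:sweep}

Cut the array into consecutive \emph{blocks} $Y_1,\dots,Y_b$ of $M$ keys each. Let $\Lambda_i=\{c\}$ if more than $3M/4$ keys of $Y_i$ have color $c$, and let $\Lambda_i=\emptyset$ if there is no such color. With these licenses, $|Y_i(x)|\ge M/4$ for every key $x$.

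A \emph{left sweep} turns labels $\ell(u)\in\{1,\dots,b\}$ into new labels $\ell'(u)\le\ell(u)$. It carries a bag of keys, which is initially empty. For $i=b,b-1,\dots,2$, it does the following.
\begin{enumerate}[noitemsep]
\item Add the keys with $\ell(u)=i$ to the bag.
\item Call $\Count(\text{bag},Y_{i-1},\Lambda_{i-1})$.
\item Remove from the bag every key $u$ with $\hat a(u)\ge M/10$, and set $\ell'(u)=i$.
\end{enumerate}
All other keys get $\ell'(u)=1$. A \emph{right sweep} is the mirror image. It runs through $i=1,\dots,b-1$, uses $Y_{i+1}$ and $\Lambda_{i+1}$, and counts larger keys instead of smaller ones.

A phase labels each key by the index of its block, applies a left sweep, and applies a right sweep to the resulting labels. Both sweeps use the same blocks. We write $j(u)$ for the final label.

\subsection{Local ranking}\label{sec:local}

For $i=1,\dots,b$, define
\[
X_i=\{u:j(u)=i\},\qquad W_i=\{u:|j(u)-i|\le3\},\qquad n_i=|\{u:j(u)\le i-4\}| .
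\]
The ranks of the keys in $X_i$ are estimated as follows. Call $\Count(W_i,W_i,\emptyset)$ to obtain estimates $\hat a$. For $u\in X_i$, let $C(u)$ be the set of keys $v\in W_i$ that have the color of $u$ and satisfy $|\hat a(v)-\hat a(u)|\le2\theta$. We say that $u$ is \emph{crowded} if $|C(u)|>30\theta$.

Let $\Lambda_i'$ be the set of colors with more than $5\zeta$ crowded keys in $X_i$. Call $\Count(X_i,W_i,\Lambda'_i)$ to obtain estimates $\hat a'$. For $u\in X_i$ of color $c$, put
\[
\hat r(u)=
\begin{cases}
\hat a'(u)&\text{if }c\in\Lambda_i',\\
\hat a(u)+|\{v\in W_i\text{ of color }c:\ \hat a(v)<\hat a(u)-2\theta\}|&\text{otherwise.}
\end{cases}
\]
The estimated rank $p(u)$ is the point of the interval $[(i-2)M,(i+1)M]$ nearest to $1+n_i+\hat r(u)$.

\subsection{Description of SweepSort}

Algorithm~\ref{alg:sweep} combines these steps. Its last phase replaces local ranking by exhaustive bichromatic comparisons between nearby keys.

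\begin{algorithm}[ht]
\caption{SweepSort}\label{alg:sweep}
\begin{algorithmic}
\STATE put the keys in an array and append the artificial keys
\FOR{$M=n,n/4,\dots,M_0$}
\STATE compute the labels $j$ by a left sweep and a right sweep (Section~\ref{sec:sweep})
\IF{$M>M_0$}
\STATE compute the estimated ranks $p$ (Section~\ref{sec:local})
\STATE rearrange the array by increasing $p$, breaking ties arbitrarily
\ENDIF
\ENDFOR
\STATE compare all pairs $u,v$ of different colors with $|j(u)-j(v)|\le2$
\STATE read off the stripes and their order, and sort each stripe by mergesort
\end{algorithmic}
\end{algorithm}

\section{SweepSort Analysis: Proof Structure}\label{sec:structure}

Suppose that a set contains nearly all keys of some interval of the sorted order. If it has many keys of color $c$ in this interval with few other keys between them, then the Hamiltonian has many edges of color $c$ there. These edges pay for licensing $c$. The inference fails for an arbitrary set, since the separating keys may lie elsewhere in the array. The sweeps bring almost all such keys back, in the following sense.

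\begin{definition}[Sharp labels]
Labels $j$ are \emph{sharp} if, for every integer $k$,
\[
|\{u: j(u)\le k,\ \rk(u)>(k+1)M\}|\le2\zeta
\quad\text{and}\quad
|\{u: j(u)>k,\ \rk(u)\le(k-1)M\}|\le2\zeta .
\]
\end{definition}

\begin{lemma}[Sweeps]\label{lem:sweeps}
If the array has disorder at most $M/20$, then the two sweeps produce sharp labels. They make $O(n)$ comparisons, of which $O(h_c)$ are within color $c$, for every $c$.
\end{lemma}

A key may have to travel through many blocks, so the sweep cannot afford to lose even a small fixed number of keys in each. We bound the loss at a block by a small multiple of the number of misplaced keys in that block. The disorder then bounds the sum of these numbers over all blocks.

\begin{lemma}[Local ranking]\label{lem:ranking}
If the labels are sharp, then the array arranged by $p$ has disorder at most $M/80$. Computing $p$ takes $O(n)$ comparisons, of which $O(h_c)$ are within color $c$, for every $c$.
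\end{lemma}

Thus each phase costs $O(H)$ and establishes the hypothesis of the next one.

\section{SweepSort: Detailed Analysis}\label{sec:analysis}

For an interval $J$ of ranks, let $h_c(J)$ count the edges of the Hamiltonian whose endpoints both have color $c$ and rank in $J$.

\subsection{Accuracy of sampling}

In a call of $\Count$, we say that $x\in X$ is \emph{accurate} if $|\hat a(x)-a(x)|\le\theta$.

\begin{lemma}\label{lem:count}
Every call $\Count(X,Y,\Lambda)$ has the following properties.
\begin{enumerate}[label=(\alph*),noitemsep]
\item All but at most $\zeta$ keys of $X$ are accurate.
\item If $Y$ has exactly $\tau\le M/20$ keys of rank at most $t$, then at most $\eps^2\tau$ keys $x\in X$ of rank at most $t$ have $\hat a(x)\ge M/10$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $T\subseteq Y$, let $e_x(T)$ be $m/d$ times the number of edges from the vertex of $x$ to the vertices of $T$. The eigenvalue bound gives $\sum_{x\in X}(e_x(T)-|T|)^2\le\lambda^2m^2|T|$. Say that $x$ \emph{misjudges} $T$ if $|e_x(T)-|T||>\theta/4$. Then at most $\eta|T|$ keys misjudge $T$, where
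\[
\eta=16\lambda^2m^2/\theta^2=\eps^3/1024 .
\]

(a) Choose initial segments $\emptyset=T_0\subseteq T_1\subseteq\dots\subseteq T_K=Y$ of the sorted order of $Y$, with $K=2m/\theta=32/\eps$ and $|T_k\setminus T_{k-1}|\le\theta/2$. Consider the sets $T_1,\dots,T_K$ and all their color classes. Their total size is at most $2Km$, so at most $2Km\eta=\zeta$ keys misjudge any of them.

Let $x$ be any other key. The set $T_k\cap Y(x)$ is $T_k$ with at most one color class removed, so $e_x(T_k\cap Y(x))$ is within $\theta/2$ of $|T_k\cap Y(x)|$ for every $k$. For some $k$, the set $\{y\in Y(x):y<x\}$ lies between $T_{k-1}\cap Y(x)$ and $T_k\cap Y(x)$. Since $e_x$ is monotone, $|\hat a(x)-a(x)|\le\theta/2+\theta/2$.

(b) Let $T$ consist of the $\tau$ keys. If $\rk(x)\le t$ and $\hat a(x)\ge M/10$, then $e_x(T)\ge\hat a(x)\ge|T|+M/20$. So $x$ misjudges $T$, and there are at most $\eta\tau\le\eps^2\tau$ such keys.
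\end{proof}

\subsection{The sweeps produce sharp labels}

\begin{lemma}\label{lem:onesweep}
Let the array have disorder at most $M/20$. Suppose that each value of $\ell$ is taken at most $2M$ times and that, for every $k$, at most $M/2$ keys have $\ell(u)>k$ and $\rk(u)\le kM$. Then a left sweep carries at most $M$ keys from each step to the next, and for every integer $k$:
\begin{enumerate}[label=(\roman*),noitemsep]
\item at most $\zeta$ keys have $\ell'(u)\le k<\ell(u)$ and $\rk(u)>kM$;
\item at most $\zeta$ keys have $\ell'(u)>k$ and $\rk(u)\le(k-1)M$.
\end{enumerate}
\end{lemma}

\begin{proof}
Both sets are empty unless $1\le k<b$. We prove (i) and the bound on the bag by downward induction on $k$. At step $k+1$ the bag holds at most $3M\le m$ keys, so the call of $\Count$ is legal. At most $M/20$ keys of $Y_k$ have rank greater than $kM$. Hence every key $u$ in the bag with $\rk(u)>kM$ has $a(u)\ge M/4-M/20=M/5$, and it leaves the bag if it is accurate. The keys that remain are exactly those with $\ell'(u)\le k<\ell(u)$. Lemma~\ref{lem:count}(a) now gives (i), and at most $\zeta+M/2\le M$ keys remain.

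For (ii), let $\tau_i$ be the number of keys in $Y_i$ of rank at most $(k-1)M$. The disorder bound at $t=(k-1)M$ gives $\sum_{i\ge k}\tau_i\le M/20$. By Lemma~\ref{lem:count}(b), for each $i>k$ at most $\eps^2\tau_{i-1}$ keys of rank at most $(k-1)M$ receive label $i$. The total is at most $\eps^2M/20\le\zeta$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sweeps}]
The block indices $\ell$ satisfy the hypotheses of Lemma~\ref{lem:onesweep}. After the left sweep, each value of $\ell'$ is taken at most $M+M$ times. By the disorder bound and (i), at most $M/20+\zeta\le M/2$ keys have $\ell'(u)\le k$ and $\rk(u)>kM$. So the mirror image of Lemma~\ref{lem:onesweep} applies to the right sweep, and gives:
\begin{enumerate}[noitemsep]
\item[(i$'$)] at most $\zeta$ keys have $\ell'(u)\le k<j(u)$ and $\rk(u)\le kM$;
\item[(ii$'$)] at most $\zeta$ keys have $j(u)\le k$ and $\rk(u)>(k+1)M$.
\end{enumerate}
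The first condition for sharpness follows from (ii$'$). A key with $j(u)>k$ and $\rk(u)\le(k-1)M$ is counted in (ii) or in (i$'$), which gives the second.

Each block is the reference set of at most two calls, so there are $O(n)$ comparisons. Suppose that $c\in\Lambda_i$, and let $I_i=((i-1)M,iM]$. At most $M/10$ keys of $Y_i$ have rank outside $I_i$. Therefore at least $3M/4-M/10$ of the $M$ keys with rank in $I_i$ have color $c$, and at most $7M/20$ do not. Each of the latter lies on at most two edges of the Hamiltonian, so
\[
h_c(I_i)\ge M-1-7M/10\ge M/4 .
\]
The calls that use $Y_i$ thus make $O(h_c(I_i))$ comparisons within color $c$. The intervals $I_i$ are disjoint, so the total is $O(h_c)$.
\end{proof}

\subsection{Local ranking reduces the disorder}

Define the intervals of ranks $Q_i=((i-2)M,(i+1)M]$ and $J_i=((i-3)M,(i+2)M]$. For $u\in X_i$, let $r(u)$ be the number of keys of $W_i$ smaller than $u$.

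\begin{lemma}\label{lem:window}
If the labels are sharp, then for every $i$:
\begin{enumerate}[label=(\alph*),noitemsep]
\item at most $4\zeta$ keys of $X_i$ have rank outside $Q_i$;
\item $|W_i|\le10M$, and at most $4\zeta$ keys with rank in $J_i$ lie outside $W_i$;
\item if $u\in X_i$ has rank in $Q_i$, then $|\rk(u)-(1+n_i+r(u))|\le2\zeta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is sharpness at $k=i$ and $k=i-1$. Now use sharpness at $k=i-4$ and $k=i+3$. It shows that all but $4\zeta$ keys of $W_i$ have rank in $((i-5)M,(i+4)M]$, so $|W_i|\le10M$. It also shows that at most $2\zeta$ keys have label at most $i-4$ and rank greater than $(i-3)M$, and that at most $2\zeta$ keys have label greater than $i+3$ and rank at most $(i+2)M$. This proves (b). In (c), the sum $n_i+r(u)$ counts the keys smaller than $u$, except that it may include keys of the first kind and omit keys of the second.
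\end{proof}

\begin{lemma}[Licenses are paid for]\label{lem:license}
If the labels are sharp and $c\in\Lambda_i'$, then $h_c(J_i)\ge4\theta$.
\end{lemma}

\begin{proof}
Accuracy refers here to the call $\Count(W_i,W_i,\emptyset)$. More than $5\zeta$ keys of color $c$ in $X_i$ are crowded. By Lemmas~\ref{lem:count}(a) and~\ref{lem:window}(a), one of them, say $u$, is accurate and has rank in $Q_i$. The set $C(u)\setminus\{u\}$ contains at least $30\theta-\zeta\ge28\theta$ accurate keys, so at least $14\theta$ of them lie on the same side of $u$. Let $v$ be the farthest of these. The number of keys of $W_i$ that lie between $u$ and $v$ and do not have color $c$ is
\[
|a(v)-a(u)|\le|\hat a(v)-\hat a(u)|+2\theta\le4\theta .
\]
Follow the Hamiltonian for $14\theta$ edges from $u$ towards $v$. This path does not go beyond $v$, and it stays in $J_i$ because $14\theta\le M$. By Lemma~\ref{lem:window}(b), it has at most $4\theta+4\zeta\le5\theta$ keys of other colors. So at least $14\theta-10\theta$ of its edges join two keys of color $c$.
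\end{proof}

\begin{lemma}\label{lem:estimate}
If the labels are sharp, then all but at most $2\theta$ keys $u\in X_i$ satisfy $|p(u)-\rk(u)|\le32\theta$.
\end{lemma}

\begin{proof}
Exclude the keys of $X_i$ that have rank outside $Q_i$ or are inaccurate in one of the two calls. There are at most $6\zeta$ of them. Exclude also the crowded keys whose color is not in $\Lambda_i'$. A color with a crowded key has more than $30\theta$ keys in $W_i$, so there are at most $10M/(30\theta)=1/(3\eps)$ such colors. In total we exclude at most $6\zeta+5\zeta/(3\eps)\le2\theta$ keys.

Let $u$ be any other key of $X_i$, and let $c$ be its color. If $c\in\Lambda_i'$, then $|\hat r(u)-r(u)|\le\theta$. Otherwise, consider a key $v\in W_i\setminus C(u)$ of color $c$ that is accurate in the first call. If $\hat a(v)<\hat a(u)-2\theta$, then $a(v)<a(u)$ and hence $v<u$. Likewise, $\hat a(v)>\hat a(u)+2\theta$ implies $v>u$. So the second term of $\hat r(u)$ counts the keys of color $c$ in $W_i$ that are smaller than $u$, with an error of at most $|C(u)|+\zeta\le30\theta+\zeta$. The first term counts those of other colors with an error of at most $\theta$.

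In both cases, Lemma~\ref{lem:window}(c) shows that $1+n_i+\hat r(u)$ is within $31\theta+3\zeta\le32\theta$ of $\rk(u)$. Passing to the nearest point of an interval that contains $\rk(u)$ does not increase the error.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:ranking}]
There are two calls for each $i$, and they are legal by Lemma~\ref{lem:window}(b). So there are $O(n)$ comparisons. By Lemma~\ref{lem:license}, the calls for $i$ make $O(h_c(J_i))$ comparisons within color $c$. Every rank lies in at most five of the intervals $J_i$, so the total is $O(h_c)$.

Fix $t$, and let $k=\lfloor t/M\rfloor$, $P=\{u:p(u)\le t\}$ and $A=\{u:\rk(u)\le t\}$. Every key of $P$ has label at most $k+2$, since $p(u)\ge(j(u)-2)M$. By sharpness, at most $2\zeta$ keys of $P\setminus A$ have label less than $k$. The labels $k,k+1,k+2$ account for at most $6\theta$ exceptions to Lemma~\ref{lem:estimate}. All other keys of $P\setminus A$ have rank in $(t,t+32\theta]$. Hence $|P\setminus A|\le2\zeta+38\theta\le40\theta$.

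Similarly, every key outside $P$ has label at least $k$, and at most $2\zeta$ keys of $A$ have label greater than $k+2$. The same count gives $|A\setminus P|\le40\theta$.

The set $P$ is a prefix of the new array. If $|P|\ge t$, then the keys among the first $t$ entries that have rank greater than $t$ belong to $P\setminus A$. If $|P|<t$, then the keys among the other entries that have rank at most $t$ belong to $A\setminus P$. The disorder is therefore at most $40\theta\le M/80$.
\end{proof}

\subsection{Putting everything together: Proof of Theorem~\ref{thm:main}}

\begin{proof}
The artificial keys start in their correct positions, so the initial disorder is at most $N\le n/20$. By Lemmas~\ref{lem:sweeps} and~\ref{lem:ranking} and induction, the phase of scale $M$ starts with disorder at most $M/20$. There are $O(\log N)$ phases and $n=O(N)$. Together the phases make $O(N\log N)$ comparisons, of which $O(h_c\log N)$ are within color $c$.

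In the last phase $2\zeta=1/2$, so the sets in the definition of sharpness are empty. Every key $u$ therefore has rank in $Q_{j(u)}$. It follows that each label is used at most $3M_0$ times, and that $j(v)\ge j(u)+3$ implies $u<v$. After $O(N)$ further bichromatic comparisons, the algorithm knows the order of every two keys of different colors. This determines the stripes and their order.

Mergesort makes $O(|S|\log|S|)=O((|S|-1)\log N)$ comparisons on a stripe $S$, and the numbers $|S|-1$ sum to $h_c$ over the stripes of color $c$. The total cost is $O((N+\sum_c\gamma_ch_c)\log N)=O(H\log N)$. The graphs $\Gamma$ are explicit, so every step takes polynomial time.
\end{proof}

\section{StripeSort: Definition and Analysis}\label{sec:stripe}

StripeSort is Quicksort on stripes. Its input $U$ is a union of consecutive stripes. It chooses a uniformly random pivot $p\in U$ and partitions $U$ into the stripe $S$ of $p$, the keys below $S$, and the keys above $S$. It sorts $S$ by mergesort and recurses on the other two parts. A partition procedure for complete bipartite comparison graphs was given in~\cite{JWZZ}. We need one that is linear in $|U|$ and charges its expensive comparisons to $S$ alone.

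\subsection{Finding the stripe of a pivot}

Let $\gamma=\gamma_S$. Compare $p$ with all keys of $U$ that have other colors. This splits them into a set $B^-$ of smaller keys and a set $B^+$ of larger keys. Let $R$ consist of the remaining keys of $U\setminus\{p\}$. A key of $R$ is above $S$ exactly when it exceeds some key of $B^+$, and below $S$ exactly when it is smaller than some key of $B^-$.

While $R\ne\emptyset$, we apply one of the following operations. Each has a \emph{weight} that bounds its cost.
\begin{description}
\item[Filter,] of weight $2|R|$. Choose uniformly random keys $y^-\in B^-$ and $y^+\in B^+$, omitting a choice if its set is empty. Compare them with all of $R$. Remove from $R$ the keys below $y^-$ and the keys above $y^+$.
\item[Prune $B^+$,] of weight $|B^+|$, available if $B^+\neq\emptyset$. Compare a uniformly random $x\in R$ with all of $B^+$. If some key of $B^+$ is smaller than $x$, delete from $B^+$ the keys larger than $x$.
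\item[Prune $B^-$,] the mirror image.
\item[Finish,] of weight $\gamma|R|\log(2|R|)+|R|+|B^-|+|B^+|$. Sort $R$ by binary insertion. For each $y\in B^+$ in turn, remove the largest key of $R$ as long as it exceeds $y$. Treat $B^-$ symmetrically, and stop.
\end{description}
Each operation is chosen with probability inversely proportional to its weight, as in the harmonic rule of Raghavan and Snir~\cite{RS}. The keys $\min B^+$ and $\max B^-$ are never deleted. So when the procedure ends we have $S=R\cup\{p\}$, and we know on which side of $S$ every other key lies.

\begin{lemma}\label{lem:partition}
The expected cost of the partition is $O(|U|+\gamma|S|\log|S|)$.
\end{lemma}

\begin{proof}
Let $t=|S|-1$. While the procedure runs, put
\[
\Phi=32\,(|R|+|B^-|+|B^+|)+2\gamma t\log(4t),
\]
where the last term is $0$ if $t=0$. Once it has ended, put $\Phi=0$. No operation increases $\Phi$. We claim that in every state some operation decreases $\Phi$ in expectation by at least its own weight.

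If $|R|\le2t$, then Finish does. Otherwise, by symmetry, we may assume that more than $|R|/4$ keys of $R$ lie above $S$. Let $y^*$ be the $\lceil|B^+|/2\rceil$-th smallest key of $B^+$. Suppose first that at least $|R|/8$ keys of $R$ exceed $y^*$. Filter chooses $y^+\le y^*$ with probability at least $1/2$, so it decreases $\Phi$ by at least $32|R|/16=2|R|$ in expectation. In the remaining case, at least $|R|/8$ keys of $R$ lie between $\min B^+$ and $y^*$. Prune $B^+$ chooses one of them with probability at least $1/8$, and then deletes at least half of $B^+$. This decreases $\Phi$ by at least $2|B^+|$ in expectation, and the claim follows.

Let $Z$ be the sum of the reciprocal weights in the current state. The expected weight of the next operation is at most $4/Z$, and by the claim the expected decrease of $\Phi$ is at least $1/Z$. So the expected total weight is at most four times the initial value of $\Phi$. All weights are at least $1$, so the procedure also ends with probability $1$.
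\end{proof}

\subsection{Proof of Theorem~\ref{thm:pattern}}

\begin{proof}
With probability at least $1/2$, a pivot leaves at most $3|U|/4$ keys on each side. Each key therefore belongs to $O(\log N)$ subproblems in expectation, and the terms $|U|$ in Lemma~\ref{lem:partition} contribute $O(N\log N)$. Each stripe contains a pivot exactly once and is sorted once. This gives the upper bound.

For the lower bound, there are at least $\lceil N/2\rceil!$ equally likely orders. An algorithm thus makes $\Omega(N\log N)$ comparisons in expectation, each of price at least $1$. Next fix the ranks occupied by one stripe $S$, and condition on which key has each of the other ranks. The order inside $S$ is still uniform, and only comparisons inside $S$ depend on it. Their expected number is at least $\log(|S|!)\ge\frac12|S|\log|S|$. Summing over the stripes gives expected cost at least $\frac12\sum_S\gamma_S|S|\log|S|$. The larger of the two bounds is at least half their sum.
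\end{proof}

\section{A Lower Bound for General Prices}\label{sec:lower}

The hard instances consist of long chains whose internal order is known. The sorted order cuts many of the chains at one secret position $\varphi$. Short of guessing $\varphi$, an algorithm can learn it only by finding one of $s$ special pairs among $s^2$ decoy chains. Inspecting a decoy costs about $s$, and by the birthday bound about $s^{3/2}$ inspections are needed. The Hamiltonian, however, passes through each ordinary decoy at constant cost. So the algorithm pays about $s^{5/2}$, while $H=O(s^2)$.

\subsection{The instances}

Let $s$ be a large integer, let $L=\lceil s^{5/2}\rceil$, and write $[s]=\{1,\dots,s\}$. A \emph{chain} $P$ consists of keys $P[0]<\dots<P[L]$, and its \emph{ends} are $P[0]$ and $P[L]$. A pair $(r,i)\in[s]^2$ is called a \emph{slot}. The keys are the following.
\begin{itemize}[noitemsep]
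\item For each slot $(r,i)$: a chain $G_{r,i}$, two \emph{decoy} chains $D_{r,i},\bar D_{r,i}$, and two single keys $z_{r,i},\bar z_{r,i}$.
\item For $0\le r\le s$ and $k\in[s]$: a chain $K_{r,k}$.
\item For $t\in[s]$: two chains $B_t,\bar B_t$.
\item For $r,k\in[s]$: a shorter sequence $T_{r,k}[0]<\dots<T_{r,k}[s]$.
\end{itemize}
There are $\Theta(s^2L)=\Theta(s^{9/2})$ keys. The sorted order depends on three independent uniform choices: a number $\varphi\in[L]$, a sequence of permutations $\pi_1,\dots,\pi_s$ of $[s]$, and a sequence of $2s$ distinct \emph{special} slots $x_1,y_1,\dots,x_s,y_s$. The \emph{role} of a slot says which of $x_1,y_1,\dots,x_s,y_s$ it is, if any.

For a chain $P$, put $P^-=P[0..\varphi-1]$ and $P^+=P[\varphi..L]$. The sorted order consists of an opening, rounds $r=1,\dots,s$ of two halves each, and a closing. Each part lists its pieces from smallest to largest as follows, where $k=\pi_r(i)$.
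\[
\renewcommand{\arraystretch}{1.4}
\begin{array}{lll}
\text{Opening,}&t=1,\dots,s:& D_{x_t}^-,\ \ D_{y_t},\ \ B_t^-,\ \ D_{x_t}^+,\ \ K_{0,t}^-,\ \ B_t^+\\
\text{Round $r$, first half,}&i=1,\dots,s:& G_{r,i}^-,\ \ K_{r-1,k}^+,\ \ T_{r,k}[0..i-1],\ \ (D_{r,i}),\ \ z_{r,i}\\
\text{Round $r$, second half,}&i=1,\dots,s:& \bar z_{r,i},\ \ (\bar D_{r,i}),\ \ T_{r,k}[i..s],\ \ K_{r,k}^-,\ \ G_{r,i}^+\\
\text{Closing,}&t=1,\dots,s:& \bar B_t^-,\ \ K_{s,t}^+,\ \ \bar D_{x_t}^-,\ \ \bar B_t^+,\ \ \bar D_{y_t},\ \ \bar D_{x_t}^+
\end{array}
\]
A decoy in parentheses is omitted if its slot is special. Thus every key appears exactly once.

For chains $P$ and $Q$, the \emph{link} $P\to Q$ is the set of pairs $\{P[a-1],Q[a]\}$ with $a\in[L]$. We call $a$ the \emph{index} of the pair. The pair of index $\varphi$ joins the last key of $P^-$ to the first key of $Q^+$.

The price of a pair is given by the first rule below that applies to it, and is $\infty$ if none does. All subscripts range over all their values, so the prices do not depend on the random choices.
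\begin{enumerate}
\item \emph{Free pairs, price $0$:} the pairs whose order is the same for all outcomes of the random choices.
\item \emph{Cheap links, price $1$:} $K_{0,t}\to B_t$, \ $G_{r,i}\to K_{r-1,k}$, \ $K_{r,k}\to G_{r,i}$, \ and $\bar B_t\to K_{s,t}$.
\item \emph{Probes of $(r,i,k)$, price $1$:} $T_{r,k}[i-1]$ with $D_{r,i}[0]$ or $z_{r,i}$, and $T_{r,k}[i]$ with $\bar D_{r,i}[L]$ or $\bar z_{r,i}$.
\item \emph{Expensive pairs, price $s$:}
\begin{enumerate}[noitemsep]
\item the links $B_t\to D_{r,i}$ and $\bar D_{r,i}\to\bar B_t$;
\item an end of a decoy with $K_{0,t}[0]$, with $K_{s,t}[L]$, or with an end of $B_t$ or $\bar B_t$;
\item any two keys of different decoys.
\end{enumerate}
\end{enumerate}

\begin{lemma}\label{lem:cheap}
Every outcome has $H\le16s^2$.
\end{lemma}

\begin{proof}
Consecutive keys inside a piece form free pairs, so we list the rules that cover the steps between pieces. In a row of the opening they are 4c, 4b, 4a, 4b, 2. In a row of the closing they are 2, 4b, 4a, 4b, 4c. In both parts, rule 4b joins each row to the next. These steps cost at most $12s^2$ in total.

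In a row of a first half the rules are 2, 1, 3, 1, and the last step is absent if the decoy is omitted. In a row of a second half they are 1, 3, 1, 2, and the first step is absent if the decoy is omitted. Here we use that $D_{r,i}$ is always below $z_{r,i}$ and $\bar D_{r,i}$ is always above $\bar z_{r,i}$. The steps into and out of these $2s^2$ rows are the same for all outcomes, so they are free. Each such row thus costs at most $2$.
\end{proof}

\subsection{What a comparison reveals}

A probe of $(r,i,k)$ \emph{hits} the slot $(r,i)$ if $\pi_r(i)=k$, and \emph{misses} otherwise. A probe that hits \emph{exposes} its slot. An expensive pair exposes the slots of the one or two decoys that it involves.

\begin{lemma}\label{lem:oracle}
There is an oracle for the comparisons of finite price that does not depend on $\varphi$ and has the following properties.
\begin{enumerate}[label=(\alph*),noitemsep]
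\item Its answers on free pairs, on cheap links, and on probes that miss are fixed in advance.
\item Its answer on an expensive pair, or on a probe that hits, is determined by the pair and the roles of the slots that it exposes.
\item Its answers are correct, except possibly on pairs of index $\varphi$ in links and on pairs that expose both $x_t$ and $y_t$ for some $t$.
\end{enumerate}
\end{lemma}

\begin{proof}
Free pairs need no argument. Consider a pair of index $a\ne\varphi$ in a link $P\to Q$. Its keys lie in $P^-$ and $Q^-$ if $a<\varphi$, and in $P^+$ and $Q^+$ if $a>\varphi$. So the answer is $Q[a]<P[a-1]$ whenever
\begin{equation}\label{eq:link}
Q^-\text{ precedes }P^-\qquad\text{and}\qquad Q^+\text{ precedes }P^+ .
\end{equation}
Every cheap link satisfies \eqref{eq:link} in every outcome. For $K_{0,t}\to B_t$ and $\bar B_t\to K_{s,t}$ this can be read from the opening and the closing. For the other two, note that $K_{r-1,k}^-$ comes before round $r$, the pieces $G_{r,i}^-$ and $K_{r-1,k}^+$ lie in its first half, the pieces $K_{r,k}^-$ and $G_{r,i}^+$ lie in its second half, and $K_{r,k}^+$ comes after it. The oracle answers $Q[a]<P[a-1]$ for every $a$.

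Next consider a probe of $(r,i,k)$, and let $i'=\pi_r^{-1}(k)$. If $i'>i$, then $T_{r,k}[i-1]$ and $T_{r,k}[i]$ both lie in row $i'$ of the first half of round $r$. If $i'<i$, they both lie in row $i'$ of the second half. In either case they lie between $z_{r,i}$ and $\bar z_{r,i}$, and hence above $D_{r,i}$ and below $\bar D_{r,i}$. This fixes the answer to a miss. If $i'=i$, the answer depends only on whether the slot is special.

For rule 4a, the links $B_t\to D_{x_t}$ and $\bar D_{x_t}\to\bar B_t$ satisfy \eqref{eq:link}, and the oracle answers as for cheap links. In every other link of this rule, the decoy lies entirely below or entirely above the other chain, and its role tells which. For rule 4b, the key $P[0]$ always lies in $P^-$ and $P[L]$ always lies in $P^+$. The key outside the decoy thus belongs to a fixed piece of the opening or the closing, and the role of the decoy determines the answer. For rule 4c, one decoy lies entirely below the other, in an order given by their slots and roles, unless the slots are $x_t$ and $y_t$ for some $t$. In that case the oracle gives an arbitrary fixed answer.
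\end{proof}

\subsection{Putting everything together: Proof of Theorem~\ref{thm:lower}}

\begin{proof}
Let $q=\lfloor s^{5/2}/40\rfloor$ and $g=\lceil15q/s\rceil$. Fix a deterministic algorithm. Run it against the oracle of Lemma~\ref{lem:oracle}, and stop it before its cost would exceed $q$. We bound the probabilities of three events in this run.

\emph{At least $g$ slots are hit.} Condition on the roles, and number the probes in the order in which they are made. There are at most $q$ of them. If the event occurs, let $I\subseteq[q]$ consist of the numbers of the first $g$ probes that hit a slot not hit before. The set $I$ determines the run up to the last of these probes. Indeed, a probe in this part of the run hits exactly when its number is in $I$ or it has the same triple as an earlier hit. So each candidate for $I$ prescribes the values $\pi_r(i)$ at $g$ distinct slots. A uniform permutation of $[s]$ takes $f$ prescribed values with probability at most $(s-f)!/s!\le(s!)^{-f/s}\le(e/s)^f$. The event therefore has probability at most
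\[
\binom qg\Bigl(\frac es\Bigr)^g\le\Bigl(\frac{e^2q}{gs}\Bigr)^g\le2^{-g}.
\]

\emph{Fewer than $g$ slots are hit, and both $x_t$ and $y_t$ are exposed for some $t$.} There are at most $q/s$ expensive comparisons, so in this event at most $w=\lfloor17q/s\rfloor$ slots are exposed. Condition on the permutations. Then the next slot to be exposed is determined by the roles seen so far. If the run exposes fewer than $w$ slots, expose further ones until there are $w$. The roles are assigned uniformly, so those of the first $w$ exposed slots are distributed like those of $w$ fixed slots. The event has probability at most
\[
s\Bigl(\frac{w}{s^2}\Bigr)^2\le\frac{289q^2}{s^5}\le\frac{289}{1600}.
\]

\emph{A pair of index $\varphi$ in a link is compared at positive price, or the output is the sorted order.} The run is independent of $\varphi$. It pays for at most $q$ comparisons, and its output is correct for at most one value of $\varphi$. The event has probability at most $(q+1)/L\le1/40+1/L$.

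For large $s$ the three probabilities sum to less than $1/4$. If none of the events occurs, then all answers are correct by Lemma~\ref{lem:oracle}(c), so the run agrees with the run on the true instance, and it has not output the sorted order. Hence no deterministic algorithm sorts at cost at most $q$ with probability $1/4$ or more. Averaging over random bits gives the same conclusion for randomized algorithms.

It follows that a correct algorithm has expected cost at least $3q/4$ on some outcome. By Lemma~\ref{lem:cheap}, its competitive ratio is at least $3q/(64s^2)=\Omega(\sqrt s)$. Given $N$, take the largest $s$ for which the construction has at most $N$ keys, and put the remaining keys above all others in a fixed order, with all their comparisons free. Then $s=\Theta(N^{2/9})$, and the ratio is $\Omega(N^{1/9})$.
\end{proof}

The proof also applies to algorithms that err with probability up to $1/2$, with $q/4$ in place of $3q/4$. The prices can be made positive and finite by replacing $0$ with $1/N$ and $\infty$ with $q+1$, which increases $H$ by at most $1$.

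\begin{thebibliography}{99}

\bibitem{ABC}
P.~Afshani, J.~Barbay, and T.~M. Chan.
Instance-optimal geometric algorithms.
\emph{Journal of the ACM}, 64(1), 2017.

\bibitem{AKS}
M.~Ajtai, J.~Koml\'os, and E.~Szemer\'edi.
Sorting in $c\log n$ parallel steps.
\emph{Combinatorica}, 3(1):1--19, 1983.

\bibitem{ABFKNO}
N.~Alon, M.~Blum, A.~Fiat, S.~Kannan, M.~Naor, and R.~Ostrovsky.
Matching nuts and bolts.
In \emph{SODA}, pages 690--696, 1994.

\bibitem{BF}
S.~Behnezhad and S.~Ferrante.
Generalized sorting via four-cycles.
arXiv:2611.06745, 2026.

\bibitem{Bradford}
P.~G. Bradford.
Matching nuts and bolts optimally.
Technical Report MPI-I-95-1-025, Max-Planck-Institut f\"ur Informatik, 1995.

\bibitem{CFGKRS}
M.~Charikar, R.~Fagin, V.~Guruswami, J.~Kleinberg, P.~Raghavan, and A.~Sahai.
Query strategies for priced information.
\emph{Journal of Computer and System Sciences}, 64(4):785--819, 2002.

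\bibitem{DM}
M.~Daliri and L.~Mackey.
Optimal generalized sorting.
arXiv:2612.06291, 2026.

\bibitem{GG}
O.~Gabber and Z.~Galil.
Explicit constructions of linear-sized superconcentrators.
\emph{Journal of Computer and System Sciences}, 22(3):407--420, 1981.

\bibitem{Goodrich}
M.~T. Goodrich.
Zig-zag sort: a simple deterministic data-oblivious sorting algorithm running in $O(n\log n)$ time.
In \emph{STOC}, 2014.

\bibitem{GJ}
M.~Goswami and R.~Jacob.
An algorithm for bichromatic sorting with polylog competitive ratio.
In \emph{ITCS}, 2024. arXiv:2311.05773.

\bibitem{GJ2}
M.~Goswami and R.~Jacob.
On instance-optimal algorithms for a generalization of nuts and bolts and generalized sorting.
In \emph{APPROX}, 2024. arXiv:2211.04601.

\bibitem{GK01}
A.~Gupta and A.~Kumar.
Sorting and selection with structured costs.
In \emph{FOCS}, pages 416--425, 2001.

\bibitem{GK05}
A.~Gupta and A.~Kumar.
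Where's the winner? Max-finding and sorting with metric costs.
In \emph{APPROX}, 2005.

\bibitem{HLW}
S.~Hoory, N.~Linial, and A.~Wigderson.
Expander graphs and their applications.
\emph{Bulletin of the AMS}, 43(4):439--561, 2006.

\bibitem{HKK}
Z.~Huang, S.~Kannan, and S.~Khanna.
Algorithms for the generalized sorting problem.
In \emph{FOCS}, pages 738--747, 2011.

\bibitem{JWZZ}
S.~H.-C. Jiang, W.~Wang, Y.~Zhang, and Y.~Zhang.
Algorithms for the generalized poset sorting problem.
arXiv:2304.01623, 2023.

\bibitem{KMS}
J.~Koml\'os, Y.~Ma, and E.~Szemer\'edi.
Matching nuts and bolts in $O(n\log n)$ time.
\emph{SIAM Journal on Discrete Mathematics}, 11(3):347--372, 1998.

\bibitem{KN}
W.~Kuszmaul and S.~Narayanan.
Stochastic and worst-case generalized sorting revisited.
In \emph{FOCS}, pages 1056--1067, 2021.

\bibitem{RS}
P.~Raghavan and M.~Snir.
Memory versus randomization in on-line algorithms.
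\emph{IBM Journal of Research and Development}, 38(6), 1994.

\end{thebibliography}

\appendix

\section{Other bichromatic prices}\label{app:other}

For completeness, we recall from \cite[Appendix~A]{GJ} why two colors with $\min\{\alpha,\beta\}<1$ admit a deterministic $O(\log N)$ ratio. By symmetry let $\alpha<1$. Every red key lies on an edge of the Hamiltonian of price at least $\alpha$, so sorting the red keys costs $O(H\log N)$.

If $\beta<1$, the same holds for the blue keys. The two lists can then be merged with one binary search per stripe, and there are at most $H+1$ stripes. If $\beta\ge1$, there are at most $2H$ blue keys. We locate each of them among the red keys by binary search, and then sort the blue stripes. In both cases the total cost is $O(H\log N)$.

\end{document}
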